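\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\hh}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ad}{Ad}

\title{Homology growth, pinching, and the Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

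\begin{document}

\begin{abstract}
We prove that a closed, odd-dimensional Riemannian manifold whose sectional curvatures are close enough to $-1$ has vanishing $L^2$-Betti numbers. This settles the two middle degrees left open by Donnelly and Xavier, and gives the Singer conjecture for sufficiently pinched manifolds of every dimension, with no assumption on the fundamental group. The proof is a homogenization argument on the sphere at infinity. It also gives a sharp bound on the density of small eigenvalues, a uniform sublinear bound on Betti numbers, and the conjectured sign of the $L^2$-torsion.
\end{abstract}

\maketitle

\section{Introduction}

Take finite covers of a closed hyperbolic manifold which converge to hyperbolic space. In even dimensions the middle Betti number grows in proportion to the volume. In odd dimensions no Betti number does, and this is what leaves room for such manifolds to fiber over a circle. The Singer conjecture predicts the same dichotomy in variable negative curvature: the universal cover should carry $L^2$-harmonic forms only in the middle degree, and so none at all if the dimension is odd.

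Call a Riemannian manifold \emph{$\eps$-pinched} if it is complete and its sectional curvatures lie in $[-1-\eps,-1]$. In 1984, Donnelly and Xavier \cite{DX} proved the conjecture for even-dimensional $\eps$-pinched manifolds with small $\eps$. In dimension $2k+1$ their argument misses the degrees $k$ and $k+1$, however small $\eps$ is. Anderson \cite{An} showed that it has to: for every $\eps>0$ there is a simply connected $\eps$-pinched $(2k+1)$-manifold with an infinite-dimensional space of $L^2$-harmonic $k$-forms. A proof in odd dimensions must therefore use the quotient manifold. The aim of this paper is to give one.

\begin{thmx}\label{A}
For every odd $n\geq 3$ there is an $\eps>0$ such that the universal cover of any $\eps$-pinched $n$-manifold $M$ of finite volume has no non-zero $L^2$-harmonic forms. In particular, if $M$ is closed then all of its $L^2$-Betti numbers vanish.
\end{thmx}

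Together with \cite{DX}, this proves the Singer conjecture for sufficiently pinched closed manifolds in every dimension. There are many such manifolds besides the hyperbolic ones. The first were found by Gromov and Thurston \cite{GT}, and Ontaneda's Riemannian hyperbolization \cite{On} produces one from every closed smooth manifold.

\subsection*{Relation to previous vanishing results}

The Singer conjecture is known for locally symmetric spaces, for $3$-manifolds, and for K\"ahler hyperbolic manifolds; see \cite[Chapter 11]{Lu}. It is also known for certain reflection manifolds \cite{AOS2}, and a proof in dimension four has recently appeared \cite{OAI}. The pinching constants of \cite{DX} were improved by Jost and Xin \cite{JX}. Estimates of this kind apply to every simply connected manifold with the given curvature bounds, so by Anderson's examples they cannot reach the two middle degrees. To our knowledge, no pinching hypothesis was known to imply the conjecture in any odd dimension $n\geq5$.

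Our starting point was the paper \cite{AOS} of Avramidi, Okun and Schreve. They construct closed aspherical $7$-manifolds with hyperbolic fundamental group and fast $\F_p$-homology growth, which therefore do not virtually fiber. They also construct rationally aspherical ones with $b_4^{(2)}\neq0$. To control the walls in their construction they make them pinched and apply \cite{DX}, which leaves two middle degrees undetermined on each odd-dimensional wall. Theorem \ref{A} removes that exception.

\subsection*{Small eigenvalues}

What we actually prove is quantitative. Let $P_{j,\lambda}(x,y)$ be the kernel of the spectral projection onto $[0,\lambda^2]$ of the Laplacian on $j$-forms of the universal cover, and let
\[
F_j(\lambda)=\int_M\tr P_{j,\lambda}(x,x)\,dx .
\]

\begin{thmx}\label{B}
For every odd $n\geq3$ there are $\eps,C>0$ such that every $\eps$-pinched $n$-manifold $M$ of finite volume satisfies
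\[
F_j(\lambda)\leq C\lambda\vol(M)\qquad\text{for all } j \text{ and } 0\leq\lambda\leq1 .
\]
\end{thmx}

Theorem \ref{A} is the case $\lambda=0$. The exponent of $\lambda$ is sharp, since hyperbolic manifolds attain it in the two middle degrees \cite{Lo}.

\subsection*{Homology growth and virtual fibering}

Because the constant in Theorem \ref{B} depends only on the dimension, it controls all pinched manifolds at once, and not only the covers of a fixed one.

\begin{thmx}\label{C}
For every odd $n\geq3$ there are $\eps,C>0$ such that every closed $\eps$-pinched $n$-manifold $M$ with injectivity radius at least $1$ satisfies
\[
b_j(M;\Q)\leq C\,\frac{\vol(M)}{\inj(M)}\qquad\text{for all } j.
\]
\end{thmx}

For earlier bounds of this type, in constant curvature or away from the middle degrees, see \cite{DS}. So rational homology growth never obstructs the virtual fibering of such a manifold. If $\pi_1(M)$ is virtually special, then Theorem \ref{A} has two further consequences. The $\F_p$-homology growth vanishes for all but finitely many primes \cite[Section 4]{AOS}, and a finite index subgroup maps onto $\mathbb Z$ with kernel of type $FP(\Q)$ \cite{Fi}.

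\subsection*{$L^2$-torsion}

L\"uck conjectured that a closed, negatively curved $(2k+1)$-manifold is $L^2$-acyclic, is of determinant class, and has $(-1)^k\rho^{(2)}(\widetilde M)>0$ \cite[Chapter 11]{Lu}. For hyperbolic manifolds one has $(-1)^k\rho^{(2)}(\widetilde M)=c_n\vol(M)$ with $c_n>0$ \cite{HS}. The conjecture holds for all sufficiently pinched manifolds.

\begin{thmx}\label{D}
For every $n=2k+1\geq3$ and $\vartheta>0$ there is an $\eps>0$ such that every closed $\eps$-pinched $n$-manifold $M$ is of determinant class and satisfies
\[
\bigl|(-1)^k\rho^{(2)}(\widetilde M)-c_n\vol(M)\bigr|\leq\vartheta\vol(M).
\]
\end{thmx}

We now describe the ingredients of the proof of Theorem \ref{B}.

\subsection*{Boundary values}

The $L^2$-norm of $k$-forms on $S^{2k}$ is conformally invariant. So, in $\hh^{2k+1}$, a closed $k$-form with non-zero boundary value spends a definite amount of energy on every spherical shell, and just fails to be square integrable. In variable curvature this cost can drift exponentially, and in Anderson's examples it decays. We record the drift in a positive semidefinite matrix $D_f$ attached to each frame $f$. It measures how large the mean boundary value of a form in a cone around $f$ can be, given its energy in that cone. The problem is to bound $D$.

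\subsection*{Subdivision}

A cone can be cut into many small cones, which are based at frames far away from $f$. Energy adds and mean values average, so $D_f$ is at most the average of the matrices of the small cones, up to a factor close to $1$.

\subsection*{The Liouville measure}

This is where the quotient enters. The small cones are reached from $f$ by rotations and by the frame flow, and these preserve a finite measure on the frame bundle of $M$. Averaging therefore does not increase the $L^p$-norm of $D$, and the subdivision inequality must be nearly an equality. This forces $D$ to be nearly constant over long distances, and nearly invariant under rotations.

\subsection*{Flux}

Near equality also forces the most efficient forms to have nearly constant boundary values. By rotation invariance, we can find two of them with boundary values close to $c$ and $*c$. Their wedge product then has a definite flux to infinity. But Stokes' theorem bounds this flux by their energies, which are small when $D$ is large.

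\subsection*{On the method}

The ideas come from homogenization. The subdivision inequality is the classical arithmetic mean bound for an effective conductivity, and the flux argument is a form of the div--curl lemma of Murat and Tartar \cite{Mu}. Combining near equality in such a bound with a div--curl estimate in negative Sobolev norms is modeled on the work of Armstrong and Kuusi \cite{AK} on high contrast media. The role of rotation invariance resembles the absence of invariant line fields in Mostow--Sullivan rigidity \cite{Su}. No results from these papers are used.

The argument is perturbative. It gives a very small $\eps$, which we have not computed, and it says nothing about other coefficient fields.

\begin{question}
Does Theorem \ref{A} hold for $1/4$-pinched manifolds? Does the $\F_p$-homology growth of a sufficiently pinched odd-dimensional manifold vanish for every prime $p$?
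\end{question}

\subsection*{Plan of the paper}

Section \ref{s:geom} collects the comparison geometry we need. Section \ref{s:bdry} defines boundary values of closed forms, and Section \ref{s:sub} shows how they behave under subdivision. These three sections do not involve the quotient. Section \ref{s:bound} uses the Liouville measure to bound $D$, and Section \ref{s:proofs} deduces Theorems \ref{A}--\ref{D}.

\section{Pinched geometry}\label{s:geom}

\subsection*{Conventions}

Throughout, $n=2k+1\geq3$, and $X$ is an oriented, simply connected, $\eps$-pinched $n$-manifold. Forms are real. The parameters are chosen in the following order.
\begin{itemize}
\item $\delta>0$ is small in terms of $n$, and $R=32\log(1/\delta)$, so that $e^{-R/8}=\delta^4$.
\item $\eps$, and a parameter $\eta\in(0,1]$ introduced in Section \ref{s:sub}, are small in terms of $n$ and $\delta$. In particular, $\eps R\leq1/2$.
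\end{itemize}
The constants denoted by $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $n$. We fix exponents $p$ and $q$ by
\[
p=16k,\qquad 2/q=1+1/p.
\]

\subsection*{Polar coordinates}

A \emph{frame} $f$ is a positively oriented orthonormal basis $(e_0,\dots,e_{2k})$ at a point $x\in X$. The group $SO(n)$ acts on frames on the right. The \emph{frame flow} $\Phi^t$ moves $f$ by parallel transport along the geodesic in the direction $e_0$. It commutes with the subgroup $SO(2k)$ fixing $e_0$.

A frame gives polar coordinates $(r,\zeta)$ on $X-\{x\}$, where $\zeta$ lies in the round sphere $S=S^{2k}$. Let $z=z_f\in\R^{2k}\cup\{\infty\}$ be the stereographic coordinate of $\zeta$:
\[
\zeta(z)=\frac{(1-|z|^2,\,2z)}{1+|z|^2}.
\]
So $|z|$ is the tangent of half the angle with $e_0$. Let $B_\rho$ be the ball $|z|\leq\rho$ in $\R^{2k}$, and let $\cC_f(\rho)\subset X$ be the cone over it. We regard forms on $S$ as forms on $X-\{x\}$ by pulling back. Note that the $L^2$-norm of a $k$-form on $S$ can be computed in the coordinate $z$.

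By the Rauch comparison theorem, the metric on the sphere of radius $r$ lies between $\sinh^2r$ and $e^{2\eps r}\sinh^2r$ times the round metric. Let $\Theta=(\Theta_r)$ be a $k$-form with no $dr$-component, and let $\tau=dr\wedge\beta_r+\tau_r$ be a $(k+1)$-form. It follows that, \emph{up to a factor between $e^{-2k\eps r}$ and $e^{2k\eps r}$},
\begin{equation}\label{e:dens}
|\Theta|^2d\!\vol\approx|\Theta_r|_S^2\,dr\,d\zeta,\qquad
|\tau|^2d\!\vol\approx\Bigl(|\beta_r|_S^2+\frac{|\tau_r|_S^2}{\sinh^2r}\Bigr)dr\,d\zeta .
\end{equation}
Also, $|d\psi|\lesssim e^{-r}|d\psi|_S$ on $\{r\geq1\}$ for any function $\psi$ on $S$.

\subsection*{The radial homotopy}

Let $K$ be the operator of the Poincar\'e lemma, $(K\tau)_r=\int_0^r\beta_t\,dt$.

\begin{lemma}\label{l:K}
If $\tau$ is a $(k+1)$-form and $\cC$ is any cone with apex $x$, then
\[
\|e^{-r/4}K\tau\|_{L^2(\cC)}\lesssim\|\tau\|_{L^2(\cC)}.
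\]
\end{lemma}
\begin{proof}
By \eqref{e:dens} and Cauchy--Schwarz, the integral of $|(K\tau)_r|_S^2$ over the base of $\cC$ is at most $re^{2k\eps r}\|\tau\|^2_{L^2(\cC)}$. Multiply by $e^{2k\eps r-r/2}$ and integrate in $r$.
\end{proof}

In particular, by mollification, $dK\tau=\tau$ holds for every weakly closed $\tau\in L^2_{loc}$. If $\omega$ is a smooth $k$-form, then
\[
\bar\omega:=\omega-Kd\omega=dK\omega
\]
is smooth and closed.

\subsection*{Moving the base point}

In the next two lemmas $f'=\Phi^Rf$ is based at $x'$ and has coordinates $r',z'$. We set $y=e^Rz_f$.

\begin{lemma}\label{l:shadow}\leavevmode
\begin{enumerate}
\item $|y|\leq|z'|$ everywhere, and $|z'|\leq2|y|$ where $r\geq R+1$.
\item $r-R\leq r'\leq r-R+O(1)$ on $\cC_{f'}(2)$.
\item If $X=\hh^n$, then $y=hz'$, where $h-1$ and $|dh|$ are $O(e^{-2r'})$ on the part of $\cC_{f'}(2)$ with $r'\geq1$.
\end{enumerate}
\end{lemma}
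\begin{proof}
Consider the triangle formed by $x$, $x'$ and the given point. Let $\alpha,\alpha'$ be its angles at $x,x'$, and let $t=(r+r'+R)/2$. Then $|z_f|/|z'|=\tan(\alpha/2)\tan(\alpha'/2)$. In constant curvature $-b^2$ this product equals $\sinh b(t-R)/\sinh bt$. The two curvature bounds and angle comparison give
\[
e^{-(1+\eps)R}\bigl(1-e^{-2(t-R)}\bigr)\leq|z_f|/|z'|\leq e^{-R}.
\]
Since $t-R\geq r-R$ and $e^{-1/2}(1-e^{-2})>1/2$, this proves (1). On $\cC_{f'}(2)$ the angle $\alpha'$ is bounded below, so (2) follows from the law of cosines. For (3), we have $h=(1-e^{-2(t-R)})/(1-e^{-2t})$. Here $t$ is $1$-Lipschitz, and $t-R=r'+O(1)$ by (2).
\end{proof}

\begin{lemma}\label{l:C1}
Fix $R$. As $\eps\to0$, the change of coordinates $\exp_f^{-1}\circ\exp_{f'}$ converges to the corresponding map for $\hh^n$. The convergence is in $C^1$ on bounded sets, uniformly in $X$ and $f$.
\end{lemma}
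\begin{proof}
The curvature tensor of $X$ is within $O(\eps)$ of the hyperbolic one. Extend $f$ and $f'$ to frame fields by radial parallel transport. By the Jacobi equation, the differentials of the two exponential maps in these frame fields converge uniformly on bounded sets to their hyperbolic values. So do the connection forms of the frame fields.

Now move along a ray from $x'$. The position in the coordinates of $f$, together with the rotation between the two frame fields, satisfies an ordinary differential equation. This equation converges to the hyperbolic one and has the same initial values, so by Gronwall's inequality the position and the rotation converge. The differential of the change of coordinates is the product of this rotation with the differential of one exponential map and the inverse differential of the other.
\end{proof}

\section{Boundary values}\label{s:bdry}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Fix a smooth, radial, non-increasing function $g\geq 0$ on $\R^{2k}$ which has integral $1$ and is positive exactly on the interior of $B_1$. Let $V$ be the Euclidean space of constant $k$-forms on $\R^{2k}$. We identify constant $2k$-forms with numbers, so that $c\wedge*c=|c|^2$ for $c\in V$.

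\subsection*{Weak norms}

Let $\omega$ be a $k$-form with $e^{-r/4}\omega\in L^2(\cC_f(\rho))$. Its \emph{weak norm} is
\[
|\omega|_{f,\rho}=\inf_\beta\|e^{-r/4}(\omega-d\beta)\|_{L^2(\cC_f(\rho))},
\]
where $\beta$ ranges over smooth, compactly supported $(k-1)$-forms on $X$. A \emph{test cocycle} in $\cC_f(\rho)$ is a $(k+1)$-form $\tau$ which is weakly closed on $X$, vanishes outside $\cC_f(\rho)$, and has $\|\tau\|_f:=\|e^{r/4}\tau\|_{L^2}<\infty$. Test cocycles form the annihilator of the forms $d\beta$, so
\begin{equation}\label{e:dual}
|\omega|_{f,\rho}=\sup\Bigl\{\int\tau\wedge\omega:\ \tau\text{ a test cocycle in }\cC_f(\rho),\ \|\tau\|_f\leq1\Bigr\}.
\end{equation}
We will often use that a compactly supported, weakly closed form pairs trivially with a smooth closed form, since the latter is exact.

\subsection*{Mean values}

For $c\in V$, let $\tau_f(c)=d(\chi(r)g(z)c)$. By \eqref{e:dens}, this is a test cocycle with $\|\tau_f(c)\|_f\lesssim|c|$. Define the \emph{mean value} $A_f(\omega)\in V$ by
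\[
c\wedge A_f(\omega)=\int\tau_f(c)\wedge\omega\qquad\text{for all }c\in V .
\]
Then $|A_f(\omega)|\lesssim|\omega|_{f,2}$.

We also need closed forms with constant boundary value. Let $\gamma_c$ be a linear primitive of $c$, depending linearly on $c$. Let $\psi_0$ be a fixed cutoff function on $\R^{2k}$ equal to $1$ on $B_4$, and put $\hat c=d(\chi(r)\psi_0\gamma_c)$. Then $\hat c=c$ on $\cC_f(4)\cap\{r\geq2\}$, and $\|e^{-r/4}\hat c\|_{L^2}\lesssim|c|$.

\subsection*{Regular primitives}

\begin{lemma}\label{l:prim}
Let $\rho\in\{1/2,2\}$, and let $\tau$ be a test cocycle in $\cC_f(\rho)$ with $\|\tau\|_f\leq1$. Then there are $k$-forms $\Theta_r$ and $\alpha$ on $S$, supported in $B_{5\rho/4}$, such that $\Theta=(\Theta_r)$ satisfies $d\Theta=\tau$ on $X-\{x\}$ and
\begin{equation}\label{e:prim}
\|\alpha\|_{H^{1/8}(S)}\lesssim1,\qquad\|\Theta_r-\alpha\|_{L^2(S)}\lesssim e^{-r/8}.
\end{equation}
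Moreover, $\int\tau\wedge\hat c=\int_S\alpha\wedge c$ for all $c\in V$.
\end{lemma}
\begin{proof}
Write $\tau=dr\wedge\beta_r+\tau_r$. For small $\eps$, \eqref{e:dens} gives
\[
\int_0^\infty e^{2r/5}\Bigl(\|\beta_r\|^2_{L^2(S)}+\frac{\|\tau_r\|^2_{L^2(S)}}{\sinh^2r}\Bigr)dr\leq1 .
\]
So $\Xi_r=(K\tau)_r$ converges to a form $\Xi_\infty$ supported in $B_\rho$, and $\|\Xi_\infty-\Xi_r\|_{L^2}\lesssim e^{-r/5}$. Also $d\Xi_r=\tau_r$ on $S$ for almost every $r$.

Let $\Pi$ be the projection onto coexact forms. There are no harmonic $k$-forms on $S$, so $\Xi_\infty=\Pi\Xi_\infty+du$ with $\|u\|_{H^1}\lesssim1$. For each $j\geq1$, pick $r_j\in[j,j+1]$ with $\|\tau_{r_j}\|_{L^2}\lesssim e^{4j/5}$. In the decomposition
\[
\Pi\Xi_\infty=\Pi(\Xi_\infty-\Xi_{r_j})+\Pi\Xi_{r_j},
\]
the first term has $L^2$-norm $\lesssim e^{-j/5}$, and the second has $H^1$-norm $\lesssim e^{4j/5}$. Hence the part of $\Pi\Xi_\infty$ with frequencies above $e^j$ has $L^2$-norm $\lesssim e^{-j/5}$. It follows that $\|\Pi\Xi_\infty\|_{H^{1/8}}\lesssim1$.

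Take a cutoff function $\psi$ equal to $1$ on $B_\rho$ and supported in $B_{5\rho/4}$. Put
\[
\Theta_r=\Xi_r-d(\psi u),\qquad\alpha=\Xi_\infty-d(\psi u)=\psi\,\Pi\Xi_\infty-d\psi\wedge u .
\]
These satisfy \eqref{e:prim}. Finally, $\tau-d(\chi(r-2)\Theta)$ is closed and compactly supported, so by Stokes' theorem
\[
\int\tau\wedge\hat c=\lim_{t\to\infty}\int\chi'(r-t)\,dr\wedge\Theta_r\wedge c=\int_S\alpha\wedge c.\qedhere
\]
\end{proof}

We call $\Theta$ a \emph{regular primitive} of $\tau$, with \emph{boundary value} $\alpha$. For $|c|\lesssim1$ the form $\chi(r)gc$ has all of these properties, with $\tau=\tau_f(c)$, $\alpha=gc$ and $\rho=2$, and we count it as a regular primitive too.

\subsection*{Change of base point}

Mean values computed from two different base points nearly agree.

\begin{lemma}\label{l:base}
Let $f'=\Phi^Rf$ and $y=e^Rz_f$. Let $\omega$ be a smooth closed $k$-form with $e^{-r'/4}\omega\in L^2(\cC_{f'}(2))$. Then, for $c\in V$,
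\[
\Bigl|\int d\bigl(\chi(r-R)\,y^*(gc)\bigr)\wedge\omega-c\wedge A_{f'}(\omega)\Bigr|\leq e^{-R}|c|\,|\omega|_{f',2}.
\]
\end{lemma}
\begin{proof}
Assume $|c|=1$. Let $\Theta=\chi(r-R)y^*(gc)$ and $\Theta'=\chi(r')(z')^*(gc)$. Both are supported in $\cC_{f'}(2)$, by Lemma \ref{l:shadow}(1). For large $L$, put $\chi_L=\chi(r'-L)$. Since $(1-\chi_L)(\Theta-\Theta')$ has compact support, the quantity to be estimated is the pairing of $\omega$ with the test cocycle
\[
d\bigl(\chi_L(\Theta-\Theta')\bigr)=\chi_L(d\Theta-d\Theta')+d\chi_L\wedge(\Theta-\Theta').
\]
By \eqref{e:dens} and Lemma \ref{l:shadow}(2), the first term has $\|\cdot\|_{f'}$-norm $\lesssim e^{-L/2}$.

The second term is supported on the shell $L+1\leq r'\leq L+2$. If $X=\hh^n$, then Lemma \ref{l:shadow}(3) gives $|\Theta-\Theta'|\lesssim e^{-(k+1)L}$ on this shell, so the $\|\cdot\|_{f'}$-norm of the second term is $\lesssim e^{-3L/4}$. In general, Lemma \ref{l:C1} gives the same bound up to an error which, for fixed $R$ and $L$, tends to $0$ with $\eps$. Choose $L$ large in terms of $R$, then $\eps$ small, and apply \eqref{e:dual}.
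\end{proof}

\subsection*{Flux}

Let $\varphi=\chi(r)g(2z)$, and define
\[
Q(\omega,\omega')=\int d\varphi\wedge\omega\wedge\omega' .
\]

\begin{lemma}\label{l:flux}
Let $\omega,\omega'$ be smooth $k$-forms with $e^{-r/4}\omega$ and $e^{-r/4}\omega'$ in $L^2(\cC)$, where $\cC=\cC_f(1/2)$. All $L^2$-norms below are over $\cC$.
\begin{enumerate}
\item If $\omega$ and $\omega'$ are closed, then $|Q(\omega,\omega')|\lesssim|\omega|_{f,1/2}\,|\omega'|_{f,1/2}$.
\item $Q(\hat c,\hat c')=2^{-2k}\,c\wedge c'$ for $c,c'\in V$.
\item If $\omega$ and $\omega'$ have compact support, then
\[
|Q(\bar\omega,\bar\omega')|\lesssim\|d\omega\|\|\omega'\|+\|\omega\|\|d\omega'\|+\|d\omega\|\|d\omega'\| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $|d\varphi|\lesssim e^{-r}$, we always have
\begin{equation}\label{e:Q}
|Q(\omega,\omega')|\lesssim\|e^{-r/4}\omega\|\,\|e^{-r/4}\omega'\| .
\end{equation}
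If both forms are closed, then $Q$ is unchanged when we subtract the differential of a compactly supported form from either one. This gives (1). Part (2) is Stokes' theorem. For (3), write $\bar\omega=\omega-Kd\omega$, and likewise for $\omega'$. The term $Q(\omega,\omega')$ equals $-\int\varphi\,d(\omega\wedge\omega')$. The other three terms are bounded by \eqref{e:Q} and Lemma \ref{l:K}.
\end{proof}

\section{Subdivision}\label{s:sub}

\subsection*{The children of a frame}

For $\xi\in\R^{2k}$, let $O_\xi\in SO(n)$ be the matrix whose columns are $\zeta(\xi)$ and the unit vectors in the directions $\partial\zeta/\partial z_i$ at $\xi$. The \emph{children} of $f$ are the frames
\[
f_\xi=\Phi^R(fO_\xi),\qquad\xi\in B_3 .
\]
Put $y_\xi=e^Rz_{fO_\xi}$. This is a conformal coordinate on $S$, and $|y_\xi|$ depends only on the distance to $\zeta(\xi)$. So $v=\int_Sg(y_\xi)\,d\zeta$ does not depend on $\xi$. Let
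\[
\ell=\ell(\xi)=v^{1/2k}(1+|\xi|^2)/2=e^{-R}(1+|\xi|^2)\bigl(1+O(e^{-2R})\bigr).
\]
Then $\ell^{-2k}d\xi$ is the round measure divided by $v$. By symmetry, at every point of $S$,
\begin{equation}\label{e:pou}
\int g(y_\xi)\,\ell^{-2k}d\xi=1,\qquad\int1_{B_4}(y_\xi)\,\ell^{-2k}d\xi\lesssim1 .
\end{equation}
The derivative of $z_{fO_\xi}$ with respect to $z$ at $\xi$ is $(1+|\xi|^2)^{-1}$ times the identity. Hence, for $\xi\in B_3$ and on the set where $|y_\xi|\leq4$,
\begin{equation}\label{e:lin}
|z-\xi|\lesssim e^{-R},\qquad\ell^k\,y_\xi^*c=c+O(e^{-R}|c|)\quad\text{for }c\in V .
\end{equation}
Lemma \ref{l:shadow}(1), applied to $fO_\xi$, gives $|y_\xi|\leq|z_{f_\xi}|$. In particular, $\cC_{f_\xi}(4)\subset\cC_f(4)$.

For a $k$-form $\omega$, the rescaled mean values and weak norms of the children are
\[
a(\xi)=\ell^{-k}A_{f_\xi}(\omega),\qquad m(\xi)=\ell^{-k}|\omega|_{f_\xi,2}.
\]
The next proposition says that $a$ approximates the boundary value of $\omega$.

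\begin{proposition}\label{p:sub}
Let $\omega$ be a smooth closed $k$-form with $e^{-r/4}\omega\in L^2(\cC_f(4))$. Let $\tau$ be a test cocycle with $\|\tau\|_f\lesssim1$, and let $\Theta$ be a regular primitive with boundary value $\alpha$. Then
\[
\Bigl|\int\tau\wedge\omega-\int_{B_3}\alpha(\xi)\wedge a(\xi)\,d\xi\Bigr|\lesssim e^{-R/8}\|m\|_{L^2(B_3)} .
\]
\end{proposition}
\begin{proof}
Let $\varphi_\xi=\chi(r-R)g(y_\xi)$. The form $\tau-d(\chi(r-R)\Theta)$ is closed and compactly supported, and $\varphi_\xi\Theta=0$ for $\xi\notin B_3$. So \eqref{e:pou} gives
\[
\int\tau\wedge\omega=\int_{B_3}\Bigl(\int d(\varphi_\xi\Theta)\wedge\omega\Bigr)\ell^{-2k}d\xi .
\]
View $\alpha(\xi)$ as an element of $V$, and split $\Theta$ as the sum of the closed form $c_\xi=\ell^ky_\xi^*(\alpha(\xi))$ and the remainder $\Theta-c_\xi$. By Lemma \ref{l:base}, the forms $c_\xi$ contribute $\int\alpha\wedge a\,d\xi$, up to an error of at most
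\[
e^{-R}\int|\alpha|\,m\,d\xi\lesssim e^{-R}\|m\|_{L^2}.
\]

The remainders contribute through the forms
\[
\sigma_\xi=d\bigl(\varphi_\xi(\Theta-c_\xi)\bigr)=d\varphi_\xi\wedge(\Theta-c_\xi)+\varphi_\xi\tau .
\]
By Lemma \ref{l:shadow}, $\sigma_\xi$ is a test cocycle in $\cC_{f_\xi}(2)$, and on its support the distance to the base point of $f_\xi$ is $r-R+O(1)$. Let $U_\xi\subset S$ be the support of $g(y_\xi)$. Using $|d\varphi_\xi|\lesssim e^{R-r}$, \eqref{e:dens} and $\eps R\leq1/2$, we get
\[
\|\sigma_\xi\|^2_{f_\xi}\lesssim\int_R^\infty e^{R-r}\|\Theta_r-c_\xi\|^2_{L^2(U_\xi)}dr+e^{-R/2}\int_{\zeta\in U_\xi}e^{r/2}|\tau|^2d\!\vol .
\]
Integrate this against $\ell^{-2k}d\xi$. By \eqref{e:pou}, the last term gives $O(e^{-R/2})$. In the first term, write
\[
\Theta_r-c_\xi=(\Theta_r-\alpha)+(\alpha-\alpha(\xi))+(\alpha(\xi)-c_\xi).
\]
The first summand gives $O(e^{-R/4})$ by \eqref{e:prim} and \eqref{e:pou}. The second gives at most a constant times
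\[
\sup_{|h|\lesssim e^{-R}}\|\alpha(\cdot+h)-\alpha\|^2_{L^2}\lesssim e^{-R/4}\|\alpha\|^2_{H^{1/8}}\lesssim e^{-R/4}.
\]
The third gives $O(e^{-2R})$ by \eqref{e:lin}. Thus $\int\|\sigma_\xi\|^2_{f_\xi}\ell^{-2k}d\xi\lesssim e^{-R/4}$. By \eqref{e:dual} and Cauchy--Schwarz, the remainders contribute $\lesssim e^{-R/8}\|m\|_{L^2}$.
\end{proof}

\subsection*{Energy}

Let $w=g+\delta1_{B_4}$. For a smooth, compactly supported $k$-form $\omega$, its \emph{energy} at $f$ is
\[
N_f(\omega)=\int w(z_f)\bigl(\eta|\omega|^2+\eta^{-1}|d\omega|^2\bigr)d\!\vol .
\]
The rescaled energies of the children are $\nu(\xi)=\ell^{-2k}N_{f_\xi}(\omega)$.

\begin{lemma}\label{l:energy}
We have
\[
\int_{B_3}(g+\delta)\,\nu\,d\xi\leq(1+C\delta)N_f(\omega),\qquad\sup_{B_3}\nu\lesssim\delta^{-1}e^{2kR}N_f(\omega).
\]
\end{lemma}
\begin{proof}
Since $w$ is radial and non-increasing, $w(z_{f_\xi})\leq w(y_\xi)$. At a point where $w(y_\xi)\neq0$, \eqref{e:lin} shows that $|z_f|\leq4$ and
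\[
g(\xi)+\delta\leq g(z_f)+Ce^{-R}+\delta\leq(1+\delta)w(z_f).
\]
By \eqref{e:pou}, $\int w(y_\xi)\ell^{-2k}d\xi\leq1+C\delta$. Therefore
\[
\int_{B_3}(g(\xi)+\delta)\,w(z_{f_\xi})\,\ell^{-2k}d\xi\leq(1+C\delta)w(z_f)
\]
at every point of $X$, which proves the first inequality. The second follows from $w(z_{f_\xi})\lesssim\delta^{-1}w(z_f)$.
\end{proof}

\subsection*{The matrix of a frame}

Define
\[
D_f(c)=\sup_\omega\frac{\langle c,A_f(\omega)\rangle^2}{N_f(\omega)},\qquad T_f=\sup_\omega\frac{|\omega|^2_{f,2}}{N_f(\omega)},
\]
where $\omega$ ranges over smooth, compactly supported $k$-forms with $N_f(\omega)>0$. Since $N_f$ is a quadratic form and $A_f$ is linear, $D_f$ is a quadratic form on $V$. We identify it with a positive semidefinite matrix, and write $|\cdot|$ for the Hilbert--Schmidt norm. We will use the following properties.
\begin{itemize}
\item $|D_f|\lesssim T_f\leq(\delta\eta)^{-1}$.
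\item $D$ and $T$ are Borel functions of $f$, because the suprema, and the infimum defining the weak norm, can be taken over countable sets.
\item $D$ and $T$ are invariant under orientation preserving isometries of $X$.
\item For $O\in SO(2k)$, the matrix $D_{fO}$ is the conjugate of $D_f$ by $O$, because $g$ and $w$ are radial.
\end{itemize}
Our error terms will be measured by
\[
E_f=\delta^3\bigl(1+\|T_{f_\xi}\|_{L^p(B_3,\,d\xi)}\bigr).
\]

\begin{corollary}\label{c:sub}
Let $\omega$ be a smooth, compactly supported $k$-form, and let $N=N_f(\omega)$. Then
\begin{enumerate}
\item $|A_f(\omega)-\int ga\,d\xi|\lesssim(E_fN)^{1/2}$.
\item For $\rho\in\{1/2,2\}$ and $c\in V$,
\[
|\bar\omega-\hat c|_{f,\rho}\lesssim\|a-c\|_{L^q(B_{3\rho/2})}+(E_fN)^{1/2}.
\]
The same bound holds with $\omega$ in place of $\bar\omega$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Lemma \ref{l:K},
\[
\|e^{-r/4}(\omega-\bar\omega)\|_{L^2(\cC_f(4))}\lesssim(\eta N/\delta)^{1/2}.
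\]
Replacing $\omega$ by $\bar\omega$ therefore changes $A_f$, the weak norms at $f$, and the functions $a$ and $m$ by $O(e^{(k+1)R}(\eta N/\delta)^{1/2})$. For small $\eta$ this is at most $(\delta^3N)^{1/2}\leq(E_fN)^{1/2}$, so it can be absorbed into the error term.

Next, $m^2\leq T_{f_\xi}\nu$. Let $p'$ be the exponent dual to $p$. By Lemma \ref{l:energy},
\[
\|\nu\|_{L^{p'}(B_3)}\leq\|\nu\|_{L^1}^{1-1/p}\|\nu\|_{L^\infty}^{1/p}\lesssim\delta^{-1}e^{2kR/p}N=\delta^{-1}e^{R/8}N .
\]
H\"older's inequality now gives $e^{-R/4}\|m\|^2_{L^2}\lesssim E_fN$. So Proposition \ref{p:sub} applies to $\bar\omega$ with error $O((E_fN)^{1/2})$. Taking $\tau=\tau_f(c)$ proves (1).

For (2), let $\tau$ be a test cocycle in $\cC_f(\rho)$ with $\|\tau\|_f\leq1$. By Lemma \ref{l:prim} and Proposition \ref{p:sub},
\[
\int\tau\wedge(\bar\omega-\hat c)=\int\alpha\wedge(a-c)\,d\xi+O\bigl((E_fN)^{1/2}\bigr).
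\]
The form $\alpha$ is supported in $B_{3\rho/2}$. The exponent $q'$ dual to $q$ satisfies $1/2-1/q'=1/(32k)$. So $H^{1/8}(S)\subset L^{q'}(S)$ by the Sobolev embedding, and $\|\alpha\|_{L^{q'}}\lesssim1$. Now use H\"older's inequality and \eqref{e:dual}.
\end{proof}

\section{A uniform bound}\label{s:bound}

From now on $X$ is the universal cover of an oriented manifold $M$ of finite volume. Let $\cF$ be the frame bundle of $M$ with its Liouville probability measure, and write $\|\cdot\|_p$ for the $L^p$-norm on $\cF$. The functions $D$, $T$ and $E$ descend to bounded functions on $\cF$. The measure is preserved by $SO(n)$ and by the frame flow, so it is preserved by each of the maps $f\mapsto f_\xi$. The goal of this section is the following estimate, whose point is that the bound does not depend on $\eta$.

\begin{theorem}\label{t:bound}
There are $\delta,\eps_0,\eta_0>0$, depending only on $n$, such that $\|T\|_p\lesssim\delta^{-2}$ whenever $\eps\leq\eps_0$ and $\eta\leq\eta_0$.
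\end{theorem}

\subsection*{The subdivision inequality}

Let $(\cA D)_f=\int g(\xi)D_{f_\xi}\,d\xi$.

\begin{lemma}\label{l:voigt}
We have
\[
\|T\|_p\lesssim\delta^{-1}(1+\|D\|_p),\qquad\|E\|_p\lesssim\delta^2(1+\|D\|_p).
\]
Moreover, as quadratic forms,
\begin{equation}\label{e:voigt}
D_f\leq(1+C\delta)(\cA D)_f+C\delta^{-1}E_f\,\mathrm{Id}.
\end{equation}
\end{lemma}
\begin{proof}
Since $|a|^2\leq|D_{f_\xi}|\,\nu$, H\"older's inequality and Lemma \ref{l:energy} give
\[
\|a\|^2_{L^q(B_3)}\lesssim\delta^{-1}\|D_{f_\xi}\|_{L^p(B_3)}N_f(\omega).
\]
Corollary \ref{c:sub}(2), with $\rho=2$ and $c=0$, then shows that
\[
T_f\lesssim\delta^{-1}\|D_{f_\xi}\|_{L^p(B_3)}+E_f .
\]
By invariance of the measure, $\|T\|_p\lesssim\delta^{-1}\|D\|_p+\|E\|_p$ and $\|E\|_p\lesssim\delta^3(1+\|T\|_p)$. Since $\|T\|_p$ is finite and $\delta$ is small, the first two claims follow.

For a unit vector $c\in V$, we have $\langle c,a\rangle^2\leq D_{f_\xi}(c)\,\nu$. So Corollary \ref{c:sub}(1), Cauchy--Schwarz and Lemma \ref{l:energy} give
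\[
|\langle c,A_f(\omega)\rangle|\leq\Bigl(\bigl((1+C\delta)(\cA D)_f(c)\bigr)^{1/2}+CE_f^{1/2}\Bigr)N_f(\omega)^{1/2}.
\]
Squaring, and using $(s+t)^2\leq(1+\delta)s^2+(1+\delta^{-1})t^2$, we obtain \eqref{e:voigt}.
\end{proof}

\subsection*{Near equality}

Put $\kappa=\delta^{1/p}$. Let $D_f^\circ$ be the average of the conjugates of $D_f$ under $SO(2k)$.

\begin{lemma}\label{l:near}
If $\|D\|_p\geq1$, then
\begin{enumerate}
\item $\displaystyle\Bigl(\int g(\xi)\,\|D_{f_\xi}-D_f\|_p^p\,d\xi\Bigr)^{1/p}\lesssim\kappa\|D\|_p$,
\item $\|D-D^\circ\|_p\lesssim\kappa\|D\|_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D^+$ be the right-hand side of \eqref{e:voigt}. We have $\|\cA D\|_p\leq\|D\|_p$, and Lemma \ref{l:voigt} gives $\|D^+-\cA D\|_p\lesssim\delta\|D\|_p$. So $\|D^+\|_p\leq(1+C\delta)\|D\|_p$. Positive semidefinite matrices $Y,Z$ satisfy $|Y+Z|^p\geq|Y|^p+|Z|^p$. Applying this to $D$ and $D^+-D$, we get
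\[
\|D\|_p^p+\|D^+-D\|_p^p\leq\|D^+\|_p^p .
\]
It follows that
\begin{equation}\label{e:AD}
\|\cA D-D\|_p\lesssim\kappa\|D\|_p,\qquad\|\cA D\|_p\geq(1-C\delta)\|D\|_p .
\end{equation}
Now work in $L^p(\cF\times B_1)$, with the measure $g\,d\xi$ on the second factor. Let $Y=D_{f_\xi}$ and $Z=(\cA D)_f$. Both have norm at most $\|D\|_p$. The average of $(Y+Z)/2$ over $\xi$ is $Z$, so the norm of $(Y+Z)/2$ is at least $\|\cA D\|_p$. By Clarkson's inequality,
\[
\|(Y-Z)/2\|^p\leq\|D\|_p^p-\|\cA D\|_p^p\lesssim\delta\|D\|_p^p .
\]
Together with \eqref{e:AD}, this proves (1).

For (2), let $D'=D\circ\Phi^R$, and for $O\in SO(n)$ let $G(O)=\|D'_{fO}-D'_f\|_p$. The function $G$ is subadditive, and $G(O^{-1})=G(O)$. Let $\mu$ be the distribution of $O_{\xi'}^{-1}O_\xi$, where $\xi$ and $\xi'$ are independent with density $g$. Since
\[
G(O_{\xi'}^{-1}O_\xi)=\|D_{f_\xi}-D_{f_{\xi'}}\|_p,
\]
part (1) gives $\int G\,d\mu\lesssim\kappa\|D\|_p$.

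We claim that some convolution power of $\mu$ dominates a positive multiple of Haar measure. We have $O_0=1$, and the derivative of $\xi\mapsto O_\xi$ at $0$ has image the orthogonal complement $\mathfrak p$ of $\mathfrak{so}(2k)$ in $\mathfrak{so}(n)$. Since $\mathfrak p+[\mathfrak p,\mathfrak p]=\mathfrak{so}(n)$, there are $\xi_1,\dots,\xi_l$ in the interior of $B_1$ for which the spaces $\Ad(O_{\xi_i})\mathfrak p$ span $\mathfrak{so}(n)$. Hence
\[
(u_1,\dots,u_l)\mapsto\prod_iO_{\xi_i}O_{u_i}O_{\xi_i}^{-1}
\]
is a submersion at $0$. Each factor here has the form $O_{\xi'}^{-1}O_\xi$, with one of $\xi,\xi'$ equal to $0$. So $\mu^{*3l}$ dominates a multiple of Haar measure near the identity. The claim follows, since $SO(n)$ is compact and connected.

The measure $\mu$ depends only on $n$. By the claim and subadditivity, the Haar average of $G$ is $\lesssim\kappa\|D\|_p$. By subadditivity again, $\sup G$ is at most twice this average. For $O\in SO(2k)$, the matrix $D'_{fO}$ is the conjugate of $D'_f$ by $O$. Averaging over these $O$ and using invariance under $\Phi^R$ gives (2).
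\end{proof}

\subsection*{Proof of Theorem \ref{t:bound}}

By Lemma \ref{l:voigt}, it is enough to show that $\|D\|_p\leq1/\delta$. Suppose not. By Lemmas \ref{l:voigt} and \ref{l:near}, the function
\[
f\mapsto1+E_f+|D_f-D_f^\circ|+\|D_{f_\xi}-D_f\|_{L^p(g\,d\xi)}
\]
has $L^p$-norm $\lesssim\kappa\|D\|_p$. So there is a frame $f$ at which its value is $\lesssim\kappa|D_f|$. Fix this frame, and let $\Lambda$ be the largest eigenvalue of $D_f^\circ$. For small $\delta$ we have $|D_f|\lesssim\Lambda$, and hence
\begin{equation}\label{e:good}
1+E_f+|D_f-D_f^\circ|+\|D_{f_\xi}-D_f\|_{L^p(g\,d\xi)}\lesssim\kappa\Lambda .
\end{equation}

The complexification of $V$ is the sum of two inequivalent irreducible representations of $SO(2k)$, namely the eigenspaces of $*$. So $D_f^\circ$ commutes with $*$. Pick a unit eigenvector $c$ with eigenvalue $\Lambda$. Then $c'=*c$ is another one, and $c\wedge c'=1$.

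By \eqref{e:good}, $D_f(c)\geq(1-C\kappa)\Lambda$. So there is a smooth, compactly supported $k$-form $\omega$ with
\[
\langle c,A_f(\omega)\rangle=1,\qquad N:=N_f(\omega)\leq(1+C\kappa)/\Lambda .
\]
By \eqref{e:good} again, $N\lesssim\kappa$ and $E_fN\lesssim\kappa$.

We show that $\omega$ has nearly constant boundary value. Let $t(\xi)$ be the larger of $1$ and the operator norm of $D_{f_\xi}/\Lambda$. Then $|a|^2\leq\Lambda t\nu$, and \eqref{e:good} gives $\|t-1\|_{L^p(g\,d\xi)}\lesssim\kappa$. Using Lemma \ref{l:energy} and Corollary \ref{c:sub}(1), we get
\[
\int g\,\frac{|a|^2}{t}\leq1+C\kappa,\qquad\int g\,\langle c,a\rangle\geq1-C\kappa^{1/2},\qquad\int gt\leq1+C\kappa .
\]
Expanding the square shows that $\int g\,|a-tc|^2/t\lesssim\kappa^{1/2}$. By H\"older's inequality,
\[
\|a-tc\|^2_{L^q(g\,d\xi)}\leq\|t\|_{L^p(g\,d\xi)}\int g\,\frac{|a-tc|^2}{t}\lesssim\kappa^{1/2}.
\]
Since $g$ is bounded below on $B_{3/4}$, it follows that $\|a-c\|_{L^q(B_{3/4})}\lesssim\kappa^{1/4}$. So Corollary \ref{c:sub}(2) gives
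\[
|\bar\omega-\hat c|_{f,1/2}\lesssim\kappa^{1/4}.
\]
The same argument, applied to $c'$, gives a form $\omega'$ with $N':=N_f(\omega')\lesssim\kappa$ and $|\bar\omega'-\hat c'|_{f,1/2}\lesssim\kappa^{1/4}$.

We now estimate the flux in two ways. By parts (1) and (2) of Lemma \ref{l:flux},
\[
Q(\bar\omega,\bar\omega')=2^{-2k}+O(\kappa^{1/4}).
\]
On the other hand, $w\gtrsim1$ on $B_{1/2}$. So on $\cC_f(1/2)$ we have $\|\omega\|^2\lesssim N/\eta$ and $\|d\omega\|^2\lesssim\eta N$, and similarly for $\omega'$. Part (3) of Lemma \ref{l:flux} then gives
\[
|Q(\bar\omega,\bar\omega')|\lesssim(NN')^{1/2}\lesssim\kappa .
\]
Hence $2^{-2k}\lesssim\kappa^{1/4}$, with a constant depending only on $n$. This is false once $\delta$ is small enough.\qed

\begin{remark}
The quotient was used only through the invariant probability measure on $\cF$. In view of Anderson's examples, this use cannot be avoided.
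\end{remark}

\section{Small eigenvalues, Betti numbers, and torsion}\label{s:proofs}

We now fix $\delta$ and $\eta_0$ as in Theorem \ref{t:bound}, so that $\|T\|_p\lesssim1$ for all $\eta\leq\eta_0$. We may assume that $\eta_0\leq1/2$. By passing to a double cover, we may assume that $M$ is oriented.

\subsection*{Two standard estimates}

The curvature is bounded, so the Weitzenb\"ock formula and comparison with the scalar heat kernel give $\tr e^{-t\Delta}(x,x)\lesssim t^{-n/2}$ on $X$ for $t\leq1$. Therefore
\begin{equation}\label{e:weyl}
\tr P_{j,\lambda}(x,x)\lesssim(1+\lambda)^n\qquad\text{for all }j\text{ and }\lambda .
\end{equation}

The second estimate is that of Donnelly and Xavier \cite{DX}: for small $\eps$,
\begin{equation}\label{e:DX}
\Delta\geq1/2\quad\text{on $j$-forms, for }j\neq k,k+1 .
\end{equation}
We recall the argument. Let $b$ be a Busemann function. Its Hessian has one zero eigenvalue and $2k$ eigenvalues in $[1,1+\eps]$. For a compactly supported $j$-form $u$, Cartan's formula gives
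\[
\langle du,db\wedge u\rangle+\langle d^*u,\iota_{\nabla b}u\rangle=\int\Bigl(\langle(\Hess b)u,u\rangle-\tfrac12(\tr\Hess b)|u|^2\Bigr),
\]
where $\Hess b$ acts on forms as a derivation. For $j\leq k-1$, the right-hand side is at most $-(1-k\eps)\|u\|^2$. The left-hand side is at most $\langle\Delta u,u\rangle^{1/2}\|u\|$ in absolute value. The degrees $j\geq k+2$ follow by applying the Hodge star.

\subsection*{Proofs of Theorems \ref{A} and \ref{B}}

By \eqref{e:weyl}, \eqref{e:DX} and the Hodge star, it is enough to treat $j=k$ and $0<\lambda\leq\eta_0$. Take $\eta=\lambda$, and let $\omega$ be a unit vector in the range of $P_{k,\lambda}$. Then $\|d\omega\|\leq\lambda$. Also $d^*\omega=0$, by \eqref{e:DX} in degree $k-1$. Since $X$ is complete, $\omega$ is a limit of compactly supported forms in the graph norm of $d$. So, for every frame $f$,
\begin{equation}\label{e:small}
|\omega|^2_{f,2}\lesssim T_f\bigl(\eta\|\omega\|^2+\eta^{-1}\|d\omega\|^2\bigr)\lesssim\lambda T_f .
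\end{equation}
It remains to express the values of $\omega$ in terms of test cocycles.

Fix an even function $h$ whose Fourier transform is smooth and supported in $[-1,1]$, and which satisfies $h\geq1/2$ on $[0,1]$. Let $f$ be a frame at $x$, and let $v$ be a unit $k$-covector at $x$. Let $\beta$ be the $k$-form obtained by applying the kernel of $h(\sqrt\Delta)$ to $v$. By finite propagation speed, $\beta$ is supported in the unit ball about $x$. By \eqref{e:weyl}, $\|\beta\|+\|d^*\beta\|\lesssim1$.

Using \eqref{e:DX} in degree $k+2$, put
\[
u=\Delta^{-1}d{*}\beta,\qquad\tau=*\beta-d^*u .
\]
Then $\tau$ is closed. Since $\omega$ is coclosed, $\langle\omega,\beta\rangle=\pm\int\tau\wedge\omega$. We claim that $\|e^{r/4}\tau\|\lesssim1$. For $\phi=\min(r,s)/4$, with $s>0$, we have
\[
\tfrac12\|e^\phi u\|^2\leq\|(d+d^*)(e^\phi u)\|^2=\langle\Delta u,e^{2\phi}u\rangle+\||d\phi|e^\phi u\|^2\leq C\|e^\phi u\|+\tfrac1{16}\|e^\phi u\|^2 .
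\]
This bounds $\|e^\phi u\|$ and $\|e^\phi d^*u\|$ independently of $s$, and the claim follows.

Fix rotations $O_1,\dots,O_l\in SO(n)$ and a partition of unity $\psi_i$ on $S$, depending only on $n$, with $\psi_i$ supported where $|z_{fO_i}|<2$. Let $\Xi=K\tau$. As in the proof of Lemma \ref{l:prim}, $\|\Xi_r\|_{L^2(S)}\lesssim1$ for all $r$. Write
\[
\tau=d\bigl((1-\chi(r))\Xi\bigr)+\sum_id\bigl(\chi(r)\psi_i\Xi\bigr).
\]
The first term pairs with $\omega$ to give $O(\|d\omega\|)$. By \eqref{e:dens}, the $i$-th term of the sum is a test cocycle in $\cC_{fO_i}(2)$ of norm $\lesssim1$. So \eqref{e:dual} and \eqref{e:small} give
\[
\langle\omega,\beta\rangle^2\lesssim\lambda\Bigl(1+\sum_iT_{fO_i}\Bigr).
\]
The supremum of the left-hand side over $\omega$ is $\|P_{k,\lambda}\beta\|^2$, and this is at least $\frac14\langle P_{k,\lambda}(x,x)v,v\rangle$. Sum over an orthonormal basis of covectors $v$, and integrate over $\cF$. By Theorem \ref{t:bound},
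\[
F_k(\lambda)\lesssim\lambda\,(1+\|T\|_p)\vol(M)\lesssim\lambda\vol(M).
\]
Letting $\lambda\to0$ gives $F_k(0)=0$. This proves Theorem \ref{B}.

In particular, the non-negative continuous function $\tr P_{j,0}(x,x)$ vanishes identically for every $j$. So there are no non-zero $L^2$-harmonic forms on $X$, which is Theorem \ref{A}.\qed

\subsection*{Proof of Theorem \ref{C}}

Let $\varrho=\inj(M)\geq1$. Fix an even function $h\geq0$ with $h(0)=1$ whose Fourier transform is smooth and supported in $[-1,1]$. The kernel of $h(\varrho\sqrt\Delta)$ on $X$ is supported within distance $\varrho$ of the diagonal, while non-trivial deck transformations move every point by at least $2\varrho$. So the kernels on $M$ and on $X$ agree on the diagonal, and
\[
b_j(M;\Q)\leq\tr h(\varrho\sqrt{\Delta_M})=\int_0^\infty h(\varrho\lambda)\,dF_j(\lambda).
\]
By Theorem \ref{B} and \eqref{e:weyl}, $F_j(\lambda)\lesssim\lambda(1+\lambda)^{n-1}\vol(M)$ for all $\lambda$. Since $h$ is a Schwartz function, integration by parts bounds the integral by $C\vol(M)/\varrho$.\qed

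\subsection*{Proof of Theorem \ref{D}}

Let $\theta_j(t)=\vol(M)^{-1}\int_M\tr e^{-t\Delta_j}(x,x)\,dx$, where the heat kernel is that of $X$. By Theorem \ref{B} and \eqref{e:weyl},
\begin{equation}\label{e:heat}
\theta_j(t)\lesssim t^{-1/2}\qquad\text{for }t\geq1 .
\end{equation}
So $M$ is $L^2$-acyclic and of determinant class. Its analytic $L^2$-torsion is then independent of the metric \cite{Lo,Ma}. For any $t_0>0$ it is given by
\begin{equation}\label{e:tors}
\frac{\rho^{(2)}(\widetilde M)}{\vol(M)}=\frac12\sum_j(-1)^jj\Bigl(\frac{d}{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^{t_0}t^{s-1}\theta_j(t)\,dt+\int_{t_0}^\infty\theta_j(t)\frac{dt}{t}\Bigr);
\end{equation}
see \cite[Section 3.5]{Lu}.

We first smooth the metric, which we denote by $\mathbf g$, by running the normalized Ricci flow $\partial_t\mathbf g=-2(\mathrm{Ric}+(n-1)\mathbf g)$. Hyperbolic metrics are fixed points of this flow. Let $W$ be the difference between the curvature tensor and the tensor of constant curvature $-1$. While $|W|\leq1$, it satisfies $\partial_t|W|^2\leq\tr\Hess|W|^2+C|W|^2$. By the maximum principle, for small $\eps$ the flow exists up to time $1$ and $|W|\lesssim\eps$ throughout. So the volume changes by a factor $1+O(\eps)$. At time $1$, all covariant derivatives of the curvature are bounded in terms of $n$ and their order \cite{Sh}. After rescaling by $1+O(\eps)$, the new metric is $O(\eps)$-pinched, so \eqref{e:heat} holds for it as well.

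As $\eps\to0$, the universal covers of the smoothed metrics converge smoothly to $\hh^n$, uniformly in $M$ and in the base point. Hence the local heat traces converge for each $t$. The coefficients of their short time expansions also converge, and the remainders are uniformly bounded. For fixed $t_0$, the first term in the parentheses in \eqref{e:tors} therefore converges to its value for $\hh^n$. By \eqref{e:heat}, the second term is $O(t_0^{-1/2})$, both for $M$ and for $\hh^n$. For $\hh^n$ the whole expression equals $(-1)^kc_n$ \cite{HS}. Choosing $t_0$ large and then $\eps$ small finishes the proof.\qed

\end{document}
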